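\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\yb}{\mathbf{y}}
\newcommand{\G}{\mathcal{G}}

\title{Fluctuations of random lattice quantizers\\ and application to Zador's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zador's upper bound on the distortion of the best quantizer in dimension $n$ is the distortion of a Poisson codebook. Whether a lattice can meet it in high dimension has been an open question, the best result so far leaving an exponentially small excess. We answer it positively for all large $n$: the proportion of lattices that are strictly better than Zador's bound tends to $1/2$.

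This follows from a central limit theorem. For a Haar-distributed lattice, the relative difference between the normalized second moment and Zador's bound, divided by $\frac{2}{n}(\frac{\pi}{6n})^{1/4}(\frac{16}{27})^{n/4}$, converges to a standard Gaussian variable. The same variable governs every distortion exponent, as well as the fraction of space covered by balls centered at the lattice points.
\end{abstract}

\section{Introduction}

A lattice $\Lambda\subset\R^n$ defines a quantizer, which sends each vector to a nearest lattice point. Its quality is measured by the normalized second moment $G(\Lambda)$, the mean squared error per coordinate once $\Lambda$ is scaled to have covolume $1$ (see \cite[Chapter 2]{CS}). If arbitrary codebooks are allowed, the random coding argument of Zador \cite{Zador} shows that the optimal value is at most
\begin{align}\label{eq:zador}
Z_n=\frac{1}{n\pi}\,\Gamma\Big(1+\frac n2\Big)^{2/n}\,\Gamma\Big(1+\frac2n\Big).
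\end{align}
That argument draws the codepoints independently, so it says nothing about lattices. Our goal is to decide whether some lattice satisfies $G(\Lambda)\le Z_n$. The question is tied to Gersho's conjecture \cite{Gersho}, which predicts that optimal quantizers have congruent cells: in any dimension where the answer is negative, no lattice quantizer is optimal.

In low dimensions, lattices below $Z_n$ have been found case by case, see \cite{AA}. In high dimensions, it is shown in \cite{ZF} that the best lattices satisfy $G(\Lambda)\to1/(2\pi e)$, which is also the limit of $Z_n$. The closest work to ours is that of Ordentlich \cite[Theorem II.8]{Ord}, who proves that for large $n$ there are lattices with $G(\Lambda)\le Z_n+e^{-\Omega(n)}$. This leaves the sign of the difference open.

We identify the leading term of this difference. If $\Lambda$ is drawn from the Haar probability measure on lattices of covolume $1$, then
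\[
\frac{G(\Lambda)/Z_n-1}{\frac2n\left(\frac{\pi}{6n}\right)^{1/4}\left(\frac{16}{27}\right)^{n/4}}\ \longrightarrow\ \mathcal N(0,1)
\]
in distribution. Hence, in every large enough dimension, about half of all lattices satisfy $G(\Lambda)<Z_n$. We do not compute the threshold, so finitely many dimensions remain undecided.

The proof has two parts. The first one expresses the probability that a ball misses $\Lambda$ through a linear statistic of $\Lambda$. As in the work of Schmidt \cite{Schmidt58} on admissible lattices (see also \cite{Kim}), we use an inclusion--exclusion over linearly independent tuples, whose mean measure is known exactly. Bounding the effect of linear relations in absolute value would lose too much here. We therefore arrange the sieve by means of Whitney's broken circuits \cite{Whitney,Bry}, which allows the contribution of short relations to be resummed.

The second part is a central limit theorem for this linear statistic. Str\"ombergsson and S\"odergren \cite{SS} obtained Gaussian limits for lattice point counts in sets of subexponential volume, by the method of moments. Our statistic lives at the exponential volume $(4/3)^{n/2}$. We use instead that it is almost an eigenfunction of the Laplacian on the space of lattices, and follow the version of Stein's method developed by Meckes \cite{Meckes} for eigenfunctions.

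Section \ref{sec:main} sets the notation and states the main result. Section \ref{sec:tools} presents the two intermediate results just described. The corresponding proofs occupy Sections \ref{sec:proofs_main} and \ref{sec:proofs_tools}, and the technical lemmas are established in Appendix \ref{sec:tech}.

\section{Quantization by a random lattice}\label{sec:main}

We write $\omega_n$ for the volume of the Euclidean unit ball of $\R^n$, and $B_t$ for the closed centered ball of \emph{volume} $t$. All lattices have covolume $1$, and $\Lambda$ is distributed according to the $SL_n(\R)$-invariant probability measure on the set of such lattices. Limits are taken as $n\to\infty$, and $o_{\PP}(1)$ stands for a sequence of random variables that tends to $0$ in probability.

\subsection{Distortion and void function}

\begin{defi}
Let $x$ be uniformly distributed on $\R^n/\Lambda$, and $r>0$. The \textit{distortion} of order $r$ and the \textit{void function} of $\Lambda$ are
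\[
D_r(\Lambda)=\E_x\min_{\lambda\in\Lambda}|x-\lambda|^r,\qquad U_\Lambda(t)=\PP_x\big((\Lambda+x)\cap B_t=\emptyset\big).
\]
\end{defi}

Thus $G(\Lambda)=D_2(\Lambda)/n$, and $U_\Lambda(t)$ is the fraction of space left uncovered by the balls of volume $t$ centered at the lattice points. With $\psi(t)=t^{r/n}$, the two quantities are related by
\begin{align}\label{eq:layer}
D_r(\Lambda)=\omega_n^{-r/n}\int_0^\infty U_\Lambda(t)\,d\psi(t).
\end{align}
For a Poisson process with unit intensity the void function is $e^{-t}$, and \eqref{eq:layer} gives Zador's bound of order $r$,
\[
Z_{n,r}=\omega_n^{-r/n}\,\Gamma(1+r/n).
\]
The constant in \eqref{eq:zador} is $Z_n=Z_{n,2}/n$.

\subsection{Gaussian fluctuations around Zador's bound}

For an integrable function $f$ on $\R^n$ and $t>0$, we set
\[
S(f)=\sum_{\lambda\in\Lambda\setminus\{0\}}f(\lambda)-\int f,\qquad O_t(\lambda)=\operatorname{vol}\big(B_t\cap(B_t+\lambda)\big).
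\]
The variable $S(O_t)$ is the total overlap of one ball with all the others, minus its mean $t^2$. It accounts for the whole deviation from the Poisson case, to first order.

\begin{theorem}\label{thm:main}
Let
\[
\kappa_n=\Big(\frac{8}{3\pi n}\Big)^{1/4}\Big(\frac{16}{27}\Big)^{n/4},\qquad W_n=\frac{S(O_1)}{2\kappa_n}.
\]
Then $W_n$ converges in distribution to $\mathcal N(0,1)$. Moreover, for all fixed $t>0$ and $r>0$,
\begin{align}
e^tU_\Lambda(t)&=1+t^{3/2}\kappa_n\big(W_n+o_{\PP}(1)\big),\label{eq:mainU}\\
\frac{D_r(\Lambda)}{Z_{n,r}}&=1+\frac{r\sqrt\pi}{2n}\,\kappa_n\big(W_n+o_{\PP}(1)\big).\label{eq:mainD}
\end{align}
\end{theorem}

Theorem \ref{thm:main} is proved in Section \ref{sec:proof_main}. Since the same variable $W_n$ appears for all $t$ and $r$, one lattice can beat the Poisson codebook for several criteria at once.

\begin{corollary}\label{cor:zador}
Fix finitely many exponents $r>0$ and volumes $t>0$. The probability that $D_r(\Lambda)<Z_{n,r}$ and $U_\Lambda(t)<e^{-t}$ hold for all of them tends to $1/2$. Furthermore, for every $A>0$ and every large enough $n$, there is a lattice in $\R^n$ such that
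\[
G(\Lambda)\le Z_n\left(1-A\,n^{-5/4}\Big(\frac{16}{27}\Big)^{n/4}\right).
\]
\end{corollary}

The proof is in Section \ref{sec:proof_cor}. Theorem \ref{thm:main} gives the exact size of the gain for a typical lattice. It does not bound the gain of the best lattice from above.

\section{Void function and linear statistics}\label{sec:tools}

The only result on random lattices that we take from the literature is the mean value theorem of Siegel, Rogers and Schmidt \cite{Siegel,Rogers,Schmidt57}. For $1\le j\le n-1$ and any Borel function $F$ on $(\R^n)^j$, nonnegative or integrable, it reads
\begin{align}\label{eq:siegel}
\E\sum_{\substack{\lambda_1,\dots,\lambda_j\in\Lambda\\ \text{linearly independent}}}F(\lambda_1,\dots,\lambda_j)=\int F.
\end{align}
In other words, the mean measure of the linearly independent $j$-tuples is the Lebesgue measure.

A pair of proportional nonzero vectors of $\Lambda$ can be written uniquely as $(p\lambda,\pm q\lambda)$, with $p,q\ge1$ coprime and $\lambda\in\Lambda\setminus\{0\}$. Besides, $\int|f(px)f(qx)|dx\le(pq)^{-n/2}\|f\|_2^2$. Therefore, for $n\ge3$ and every even $f\in L^1\cap L^2$, the cases $j=1,2$ of \eqref{eq:siegel} give
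\begin{align}\label{eq:var}
\E S(f)=0,\qquad \E S(f)^2=\big(2+O(2^{-n/2})\big)\|f\|_2^2,
\end{align}
with an absolute implied constant.

\subsection{Linearization of the void function}

From now on we let $T=0.135\,n$.

\begin{prop}\label{prop:linear}
For $n$ large enough and all $0<t\le T$,
\[
\E\Big[\Big(U_\Lambda(t)-e^{-t}-\tfrac12e^{-t}S(O_t)\Big)^2\Big]\le e^{-0.268\,n}.
\]
\end{prop}

Section \ref{sec:proof_linear} contains the proof. The numerical constants should be compared with $\frac14\log\frac{27}{16}=0.1308\ldots$, the exponential rate of $\kappa_n$. Both the $L^2$ error $e^{-0.134n}$ and the neglected void probability $e^{-T}$ are exponentially smaller than $\kappa_n$.

\subsection{A central limit theorem at exponential volume}

For $\lambda\neq0$ let $u(\lambda)=\log(\omega_n|\lambda|^n)$, and let $u_0=\frac n2\log\frac43$. The image of the Lebesgue measure under $u$ is $e^udu$. Hence the formula
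\[
f_g(\lambda)=n^{-1/4}e^{-u(\lambda)/2}\,g\Big(\frac{u(\lambda)-u_0}{\sqrt n}\Big)
\]
defines a linear isometry $g\mapsto f_g$ from $L^2(\R)$ onto the radial functions of $L^2(\R^n)$. In these coordinates the overlap function has a Gaussian profile.

\begin{lem}\label{lem:overlap}
Define $g_n$ by $O_1=\sqrt2\,\kappa_nf_{g_n}$. Then $g_n$ converges in $L^2(\R)$ to the unit vector $g_\infty(s)=(\frac{3}{2\pi})^{1/4}e^{-3s^2/4}$.
\end{lem}

Lemma \ref{lem:overlap} is proved in Appendix \ref{sec:proof_overlap}. In view of \eqref{eq:var}, it is then enough to treat smooth profiles.

\begin{prop}\label{prop:clt}
Let $g:\R\to\R$ be smooth and compactly supported. Then $S(f_g)$ converges in distribution to $\mathcal N(0,2\|g\|_2^2)$.
\end{prop}

The proof, in Section \ref{sec:proof_clt}, never involves more than four lattice vectors at a time.

\section{Proofs for Section \ref{sec:main}}\label{sec:proofs_main}

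\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof_main}

We write $\|\cdot\|_{L^2(\PP)}$ for the $L^2$ norm of a random variable, and take $n$ large enough that \eqref{eq:var} gives $\E S(f)^2\le3\|f\|_2^2$.

We have $W_n=S(f_{g_n})/\sqrt2$. For every smooth compactly supported $g$, Lemma \ref{lem:overlap} yields
\[
\limsup_n\|S(f_{g_n})-S(f_g)\|_{L^2(\PP)}\le\sqrt3\,\|g_\infty-g\|_2.
\]
Applying Proposition \ref{prop:clt} and letting $g$ tend to $g_\infty$ in $L^2(\R)$ shows that $W_n$ converges to $\mathcal N(0,1)$.

Next, since $O_t(\lambda)=t\,O_1(t^{-1/n}\lambda)$, we have $O_t=t^{3/2}\sqrt2\kappa_nf_{g_{n,t}}$, where $g_{n,t}(s)=g_n(s-n^{-1/2}\log t)$. Let $\varepsilon_n(t)=\|g_{n,t}-g_n\|_2$. By Lemma \ref{lem:overlap}, $\varepsilon_n(t)$ is bounded uniformly in $n$ and $t$, and tends to $0$ for each $t$. Proposition \ref{prop:linear} now gives, for $0<t\le T$,
\begin{align}\label{eq:pointwise}
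\big\|U_\Lambda(t)-e^{-t}-\kappa_nt^{3/2}e^{-t}W_n\big\|_{L^2(\PP)}\le e^{-0.134n}+2\kappa_nt^{3/2}e^{-t}\varepsilon_n(t).
\end{align}
As $e^{-0.134n}=o(\kappa_n/n)$, this proves \eqref{eq:mainU}.

We integrate \eqref{eq:pointwise} over $(0,T]$ against $d\psi(t)=\frac rnt^{r/n-1}dt$, whose total mass $\psi(T)$ tends to $1$. Minkowski's inequality, dominated convergence and $\int_0^\infty t^{1/2}e^{-t}dt=\sqrt\pi/2$ lead to
\begin{align}\label{eq:bulk}
\int_0^T\big(U_\Lambda(t)-e^{-t}\big)d\psi(t)=\frac{r\sqrt\pi}{2n}\kappa_n\big(W_n+o_{\PP}(1)\big).
\end{align}

It remains to control the range $t>T$. By \eqref{eq:pointwise}, $\|U_\Lambda(T)\|_{L^2(\PP)}=O(e^{-0.134n})$. In particular $U_\Lambda(T)<1/2$ with probability tending to $1$. On this event the image of $B_T$ in $\R^n/\Lambda$ has measure larger than $1/2$, so it meets each of its translates. Hence $B_T-B_T=B_{2^nT}$ covers $\R^n/\Lambda$, and $U_\Lambda(2^nT)=0$. Since $U_\Lambda$ is nonincreasing,
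\[
\int_T^\infty U_\Lambda\,d\psi\le2^r\psi(T)\,U_\Lambda(T)=\frac{\kappa_n}{n}\,o_{\PP}(1).
\]
Also $\int_T^\infty e^{-t}d\psi(t)\le e^{-T}=o(\kappa_n/n)$. Thus \eqref{eq:bulk} still holds with $T$ replaced by $\infty$. Since $\Gamma(1+r/n)\to1$, \eqref{eq:mainD} follows from \eqref{eq:layer}. \qed

\subsection{Proof of Corollary \ref{cor:zador}}\label{sec:proof_cor}

The limit of $W_n$ has no atom at $0$. So, with probability tending to $1$, each of the finitely many differences $D_r(\Lambda)-Z_{n,r}$ and $U_\Lambda(t)-e^{-t}$ has the sign of $W_n$. The first claim follows from $\PP(W_n<0)\to1/2$. For the second one, \eqref{eq:mainD} with $r=2$ shows that the probability of the stated inequality tends to $\PP\big(\mathcal N(0,1)\le-\frac A2(6/\pi)^{1/4}\big)>0$. \qed

\section{Proofs for Section \ref{sec:tools}}\label{sec:proofs_tools}

Given a tuple $\yb=(y_1,\dots,y_m)$ of vectors and $a\in\R^m$, we write $a\cdot\yb=\sum_ia_iy_i$. A \textit{relation} is a pair $(q,a)\in\Z_{\ge1}\times\Z^m$ whose entries have greatest common divisor $1$, and its \textit{height} is $q^2+|a|^2$. It is \textit{long} if $q\ge2$ or $|a|^2\ge7$. A vector $a\in\Z^m$ is \textit{short} if $\sum_ia_i=1$ and $|a|^2\in\{3,5\}$.

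\subsection{Proof of Proposition \ref{prop:linear}}\label{sec:proof_linear}

Proposition \ref{prop:linear} comes down to three moment estimates. Let
\[
v_t=\int O_t^2=\operatorname{vol}\{(\xi_1,\xi_2,\xi_3)\in B_t^3\mid\xi_1+\xi_2-\xi_3\in B_t\}\le t^3.
\]

\begin{lem}\label{lem:moments}
Uniformly in $0<t\le T$, and up to errors $O(e^{-0.269n})$,
\begin{align*}
\mathrm{(I)}&&\E U_\Lambda(t)&=e^{-t}(1+v_t/8),\\
\mathrm{(II)}&&\E U_\Lambda(t)^2&=e^{-2t}(1+3v_t/4),\\
\mathrm{(III)}&&\E\big[U_\Lambda(t)\,(S(O_t)+t^2)\big]&=e^{-t}(t^2+t^2v_t/8+v_t).
\end{align*}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Up to errors $O(n^2e^{-0.269n})$, Lemma \ref{lem:moments} and \eqref{eq:var} give
\begin{gather*}
\E\big(U_\Lambda(t)-e^{-t}\big)^2=\tfrac12e^{-2t}v_t,\qquad \E S(O_t)^2=2v_t,\\
\E\big[(U_\Lambda(t)-e^{-t})S(O_t)\big]=e^{-t}v_t.
\end{gather*}
When the square in Proposition \ref{prop:linear} is expanded, the main terms add up to $e^{-2t}v_t(\frac12-1+\frac12)=0$.
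\end{proof}

To prove Lemma \ref{lem:moments} we work with two random translates of $\Lambda$ at once. Given $\Lambda$, let $x_1,x_2$ be independent and uniform on $\R^n/\Lambda$, and let $e_1,e_2$ be the canonical basis of $\R^2$. Set
\[
\G=\{(\xi,e_j)\mid j\in\{1,2\},\ \xi\in\Lambda+x_j\}\subset\R^{n+2}.
\]
We call $\xi$ the \textit{position} and $j$ the \textit{colour} of the point $(\xi,e_j)$. Integrals over such points are taken with respect to the Lebesgue measure on positions and the counting measure on colours. Note that $\G$ consists of the elements ending with $e_1$ or $e_2$ in the lattice of $\R^{n+2}$ generated by $\Lambda\times\{0\}$, $(x_1,e_1)$ and $(x_2,e_2)$.

The next two lemmas, proved in Appendices \ref{sec:proof_mean} and \ref{sec:proof_small}, measure the arithmetic and the geometric cost of a relation.

\begin{lem}\label{lem:mean}
Let $1\le m\le n-1$, and let $(q,a)$ be a relation.
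\begin{enumerate}
\item[i)] The linearly independent tuples $\yb\in\Lambda^m$ with $a\cdot\yb/q\in\Lambda$ have mean measure $q^{-n}d\yb$.
\item[ii)] The linearly independent tuples $\yb\in\G^m$ have mean measure $d\yb$. Those for which $a\cdot\yb/q\in\G$ have mean measure at most $q^{-n}d\yb$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:small}
Let $\xi=(\xi_1,\dots,\xi_m)$ be independent and uniform on a centered ball $B\subset\R^n$, with $m+1\le0.99n$. For every relation $(q,a)$ such that $a$ has $\nu$ nonzero entries,
\begin{align}\label{eq:relation}
q^{-n}\,\PP(a\cdot\xi/q\in B)\le(2\sqrt n)^\nu\Big(\frac{e}{q^2+|a|^2}\Big)^{n/2}.
\end{align}
Moreover, there is an absolute integer $L\ge2$ such that the following holds for large $n$, with absolute implied constants. Let $\mathcal A$ be a set of short vectors, and $P_{\mathcal A}=\PP(a\cdot\xi\in B\text{ for all }a\in\mathcal A)$.
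\begin{enumerate}
\item[i)] If $|\mathcal A|\ge2$, or if some $a\in\mathcal A$ has $|a|^2=5$, then $P_{\mathcal A}\le n^{O(1)}e^{-0.32n}$.
\item[ii)] If $|\mathcal A|=L$, then $P_{\mathcal A}\le n^{O(1)}(e/8)^{n/2}$.
\item[iii)] The sum of $q^{-n}\PP(a\cdot\xi/q\in B)$ over all long relations is at most $n^{O(1)}(e/8)^{n/2}$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:moments}]
The three cases are handled together, with the following choices of an integer $p$ and a window $\Omega$:
\[
\begin{array}{lll}
\mathrm{(I)}&p=0,&\Omega=B_t\times\{e_1\},\\
\mathrm{(II)}&p=0,&\Omega=B_t\times\{e_1,e_2\},\\
\mathrm{(III)}&p=2,&\Omega=B_t\times\{e_1\}.
\end{array}
\]
Let $\tau\le2T=0.27n$ be the measure of $\Omega$, and set $\mathcal E=\G\cap\Omega$ and $\Omega'=B_t\times\{e_2\}$. A \textit{mark} is an ordered $p$-tuple $z$ of distinct points of $\G\cap\Omega'$. When $p=0$ there is exactly one mark. When $p=2$ the two points of a mark are linearly independent, and the mean number of marks given $\Lambda$ is $\sum_{\lambda\ne0}O_t(\lambda)=S(O_t)+t^2$. In each case the quantity to estimate is therefore
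\[
Q=\E\sum_z\one_{\mathcal E=\emptyset}.
\]

\medskip\noindent\textbf{Step 1: the sieve.}
Fix a mark $z$, and order $\R^{n+2}$ lexicographically. A \textit{circuit} is a minimal subset of $\mathcal E$ that is linearly dependent modulo the span of $z$. Looking at colours, no point of $\mathcal E$ lies in this span, so circuits have at least two elements. A \textit{broken circuit} is a circuit deprived of its least element. Let $w_k(z)$ be the number of $k$-subsets of $\mathcal E$ that contain no broken circuit. Such subsets contain no circuit, hence are independent modulo the span of $z$.

If $\mathcal E$ is empty, then $\sum_{k\le K}(-1)^kw_k(z)=1$ for every $K\ge0$. Otherwise the least element of $\mathcal E$ belongs to no broken circuit. Then $w_k=w'_k+w'_{k-1}$, where $w'_k$ counts the subsets as above that avoid this element, and the sum equals $(-1)^Kw'_K$. Consequently
\[
Q_K=\sum_{k=0}^K(-1)^k\,\E\sum_zw_k(z)
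\]
is an upper bound on $Q$ for even $K$, and a lower bound for odd $K$. It suffices to estimate $Q_K$ for $K\in\{\lfloor0.98n\rfloor,\lfloor0.98n\rfloor+1\}$.

\medskip\noindent\textbf{Step 2: reduction to short vectors.}
Let $k\le K$, and let $y_1,\dots,y_k\in\mathcal E$ be such that the $(k+p)$-tuple $\yb=(y_1,\dots,y_k,z)$ is linearly independent. The set $\{y_1,\dots,y_k\}$ contains a broken circuit if and only if there is a relation $(q,a)$ such that $a\cdot\yb/q$ lies in $\mathcal E\setminus\{y_1,\dots,y_k\}$ and precedes every $y_i$ with $i\le k$ and $a_i\neq0$. Adding the last two coordinates gives $q=\sum_ia_i$. If $q=1$, then $|a|^2$ is odd and different from $1$. Hence either the relation is long, or $q=1$ and $a$ is short.

For a short $a$, let $E_a$ be the event that $a\cdot\yb$ lies in $\Omega$ and precedes every $y_i$ with $i\le k$ and $a_i\ne0$. On $E_a$, the point $a\cdot\yb$ automatically lies in $\G$, and differs from $y_1,\dots,y_k$ by independence. The event $E_a$ is a condition on $\yb$ alone, in which $\Lambda$ does not appear. Let $X$ be the number of short $a$ for which $E_a$ holds, and $R$ the number of long relations with $a\cdot\yb/q\in\mathcal E$. By Bonferroni's inequalities,
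\begin{align}\label{eq:bonf}
\Big|\one_{\text{no broken circuit}}-\sum_{|\mathcal A|<L}(-1)^{|\mathcal A|}\prod_{a\in\mathcal A}\one_{E_a}\Big|\le\binom XL+R,
\end{align}
where $\mathcal A$ ranges over sets of short vectors of $\Z^{k+p}$.

We sum \eqref{eq:bonf} over all independent $\yb$ and take expectations. There are $n^{O(1)}$ sets of $L$ short vectors. So, by Lemma \ref{lem:mean} ii) and Lemma \ref{lem:small} ii), iii), the right-hand side contributes at most $t^p\tau^kn^{O(1)}(e/8)^{n/2}$.

\medskip\noindent\textbf{Step 3: resummation.}
Say that $\mathcal A$ \textit{uses} an index $i\le k$ if $a_i\ne0$ for some $a\in\mathcal A$. For $0\le s\le5L$, define
\[
\Pi_s=\sum_{\mathcal A}(-1)^{|\mathcal A|}\int_{\Omega^s\times\Omega'^p}\prod_{a\in\mathcal A}\one_{E_a},
\]
the sum being over the sets of fewer than $L$ short vectors of $\Z^{s+p}$ that use all of $1,\dots,s$. This sum has a bounded number of terms, does not depend on $k$, and satisfies $|\Pi_s|\le n^{O(1)}$. Sorting the sets $\mathcal A$ of \eqref{eq:bonf} by the indices they use, and applying Lemma \ref{lem:mean} ii), we get
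\[
k!\;\E\sum_zw_k(z)=\sum_{s\le\min(k,5L)}\binom ks\Pi_s\tau^{k-s}+O\big(\tau^kn^{O(1)}(e/8)^{n/2}\big).
\]
It follows that
\[
Q_K=\sum_{s\le5L}\frac{(-1)^s\Pi_s}{s!}\sum_{j=0}^{K-s}\frac{(-\tau)^j}{j!}+O\big(e^\tau n^{O(1)}(e/8)^{n/2}\big).
\]
Since $\frac12\log(8/e)>0.5397$, the last term is $O(e^{-0.269n})$. The inner sum differs from $e^{-\tau}$ by at most $\tau^l/l!\le(e\tau/l)^l$, where $l=K-s+1=0.98n+O(1)$. This is $O(e^{-0.28n})$, because $0.98\log\frac{0.98}{0.27e}>0.283$. We conclude that
\begin{align}\label{eq:Q}
Q=e^{-\tau}\sum_{s\le5L}\frac{(-1)^s\Pi_s}{s!}+O(e^{-0.269n}).
\end{align}

\medskip\noindent\textbf{Step 4: main terms.}
By Lemma \ref{lem:small} i), all the sets $\mathcal A$ can be absorbed in the error of \eqref{eq:Q}, except $\mathcal A=\emptyset$ and $\mathcal A=\{a\}$ with $|a|^2=3$. The empty set contributes $t^p$ to the sum in \eqref{eq:Q}.

Consider the vectors $a$ with $|a|^2=3$ that vanish on the mark. Then $s=3$, and there are three of them, all equivalent to $a\cdot\yb=y_1+y_2-y_3=:y_0$. The quadruples of $\Omega^4$ with $y_0+y_3=y_1+y_2$ have measure $\chi v_t$ with respect to $dy_1dy_2dy_3$, where $\chi$ is the number of compatible colourings. We have $\chi=1$ in cases (I) and (III), and $\chi=6$ in case (II). The symmetries of a parallelogram preserve this measure and act transitively on the four vertices, so $y_0$ is the least vertex on a quarter of it. These vectors contribute $\frac1{3!}\cdot3\cdot\frac{\chi v_t}4\,t^p=\chi v_tt^p/8$.

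In case (III), there remain the vectors $a$ that do not vanish on the mark $z=(z_1,z_2)$. For $a\cdot\yb$ to have colour $1$, we need $s=1$ and $a\cdot\yb=y_1\pm(z_1-z_2)$. Exchanging $y_1$ with $a\cdot\yb$ and $z_1$ with $z_2$ shows that each of the two events $E_a$ has measure $v_t/2$. Together they contribute $v_t$. Inserting these values in \eqref{eq:Q} gives the three formulas.
\end{proof}

\subsection{Proof of Proposition \ref{prop:clt}}\label{sec:proof_clt}

Write $f=f_g$ and $W=S(f)$. We view $f$ as a function of $u$, and denote by $F=f'$ its derivative in $u$. Then $F=f_{\tilde g}$ with $\tilde g=-g/2+g'/\sqrt n$, so $\|F\|_2^2\to\|g\|_2^2/4$. For nonzero $\lambda,\lambda'$ with directions $\theta,\theta'$, let
\[
P(\lambda,\lambda')=\frac{n\langle\theta,\theta'\rangle^2-1}{n-1},\qquad\mathcal C=\sum_{\lambda,\lambda'\in\Lambda\setminus\{0\}}F(\lambda)F(\lambda')P(\lambda,\lambda').
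\]
The variable $\mathcal C$ is the normalized squared gradient of $W$. The argument rests on its concentration, which is established in Appendix \ref{sec:proof_gradient}.

\begin{lem}\label{lem:gradient}
$\mathcal C$ converges to $\|g\|_2^2/2$ in $L^1(\PP)$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:clt}]
Let $H$ run over an orthonormal basis of the symmetric traceless matrices, for the Frobenius product. Let $\partial_H$ denote the derivative at $s=0$ along the action of $e^{sH}\in SL_n(\R)$. For unit vectors $\theta,\theta'$,
\[
\sum_H\langle H\theta,\theta\rangle\langle H\theta',\theta'\rangle=\langle\theta,\theta'\rangle^2-\frac1n,\qquad\sum_H|H\theta|^2=\frac{n+1}2-\frac1n.
\]
We have $\partial_Hu=n\langle H\theta,\theta\rangle$ and $\partial_H^2u=2n(|H\theta|^2-\langle H\theta,\theta\rangle^2)$, whence $\sum_H(\partial_Hu)^2=\sum_H\partial_H^2u=n(n-1)$. With $\mathcal L=\frac1{n(n-1)}\sum_H\partial_H^2$, it follows that
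\[
\frac1{n(n-1)}\sum_H(\partial_HW)^2=\mathcal C,\qquad\mathcal Lf=f''+f'=-\frac14f+\frac1nf_{g''}.
\]
As $\int(f''+f')e^udu=0$, the second identity gives
\begin{align}\label{eq:eigen}
\mathcal LW=-\frac14W+\frac1nS(f_{g''}).
\end{align}

Let $\zeta\in\R$. The law of $\Lambda$ is invariant under $e^{sH}$, so $\E\,\partial_H(e^{i\zeta W}\partial_HW)=0$. Differentiation under the expectation is justified as follows. For fixed $n$ and $|s|\le1$, the derivative is at most a constant times the squared number of points of $\Lambda$ in a fixed ball, which is integrable by \eqref{eq:var}. Summing over $H$,
\[
\E\big[e^{i\zeta W}\mathcal LW\big]=-i\zeta\,\E\big[e^{i\zeta W}\mathcal C\big].
\]
Let $\varphi_n(\zeta)=\E e^{i\zeta W}$. Combining this identity with \eqref{eq:eigen} yields
\[
\varphi_n'(\zeta)=-4\zeta\,\E\big[e^{i\zeta W}\mathcal C\big]+\frac{4i}n\E\big[e^{i\zeta W}S(f_{g''})\big].
\]
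By Lemma \ref{lem:gradient} and \eqref{eq:var}, $\varphi_n'(\zeta)+2\|g\|_2^2\zeta\varphi_n(\zeta)$ tends to $0$ uniformly on bounded sets. So does the derivative of $e^{\|g\|_2^2\zeta^2}\varphi_n(\zeta)$. Since $\varphi_n(0)=1$, we obtain $\varphi_n(\zeta)\to e^{-\|g\|_2^2\zeta^2}$.
\end{proof}

\appendix
\section{Technical proofs}\label{sec:tech}

\subsection{Proof of Lemma \ref{lem:overlap}}\label{sec:proof_overlap}

Let $b=\frac12e^{u/n}$. The overlap $O_1$ vanishes for $b\ge1$. For $b<1$ it is twice the volume of a cap,
\[
O_1=2\frac{\omega_{n-1}}{\omega_n}\int_b^1(1-x^2)^{(n-1)/2}dx.
\]
Fix $s$ and take $u=u_0+s\sqrt n$, so that $b\to1/\sqrt3$. The integral is then equivalent to $(1-b^2)^{(n+1)/2}/(nb)$. Indeed, an upper bound is obtained by inserting the factor $x/b$, and a lower bound by restricting to $[b,b+n^{-1/2}]$ and inserting $x/(b+n^{-1/2})$. Since $\omega_{n-1}/\omega_n\sim\sqrt{n/(2\pi)}$, we get
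\[
e^{u/2}O_1\sim\frac2{\sqrt{\pi n}}\,e^{nh(u/n)},\qquad h(x)=\frac x2+\frac12\log\Big(1-\frac{e^{2x}}4\Big).
\]
At $x=u_0/n$ we have $h=\frac14\log\frac{16}{27}$, $h'=0$ and $h''=-\frac32$. Therefore
\[
g_n(s)=\frac{n^{1/4}e^{u/2}O_1}{\sqrt2\,\kappa_n}\longrightarrow\Big(\frac3{2\pi}\Big)^{1/4}e^{-3s^2/4}.
\]

The logarithm of the integral is concave and nonincreasing in $b$, and $b$ is convex in $u$. Thus $\log g_n$ is concave. Its pointwise convergence is then uniform on $[-2,2]$, and its slopes between $1$ and $2$, and between $-2$ and $-1$, tend to $-9/4$ and $9/4$. Hence $g_n(s)\le Ce^{-|s|}$ for some constant $C$ and all large $n$, and dominated convergence applies. \qed

\subsection{Proof of Lemma \ref{lem:mean}}\label{sec:proof_mean}

i) Since the entries of $(q,a)$ are coprime, the subgroup $\{c\in\Z^m\mid\langle a,c\rangle\in q\Z\}$ has index $q$. Write it as $M\Z^m$, with $|\det M|=q$. Arguing coordinatewise in a basis of $\Lambda$, the tuples $\yb\in\Lambda^m$ with $a\cdot\yb\in q\Lambda$ are exactly the tuples $M\yb'$ with $\yb'\in\Lambda^m$. The map $\yb'\mapsto M\yb'$ preserves linear independence, and has Jacobian $q^n$ on $(\R^n)^m$. The claim follows from \eqref{eq:siegel}.

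ii) Fix the colours of $y_1,\dots,y_m$. For each colour that occurs, call the first point of this colour its base point. For every other index $i$, let $\lambda_i\in\Lambda$ be the position of $y_i$ minus that of its base point. Then $\yb$ is linearly independent if and only if the $\lambda_i$ are. After averaging over $x_1$ and $x_2$, the positions of the base points have the Lebesgue measure as their mean measure, whatever $\Lambda$. The first claim is thus \eqref{eq:siegel} applied to the $\lambda_i$.

If $a\cdot\yb/q\in\G$, the entries of $a$ sum to $q$ on one colour and to $0$ on the other. Under this condition, $a\cdot\yb/q\in\G$ means that $\sum_ia_i\lambda_i\in q\Lambda$, the sum being over the indices that are not base points. The coefficients of the base points are integer combinations of $q$ and of these $a_i$, so the latter are coprime together with $q$. The second claim follows from i). \qed

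\subsection{Proof of Lemma \ref{lem:small}}\label{sec:proof_small}

We may assume that $B$ is the unit ball. On $B$, the ratio of the uniform density to the density of $\mathcal N(0,I_n/n)$ is at most $\Gamma(1+n/2)(2e/n)^{n/2}\le2\sqrt n$, by Stirling's bound.

Let $a^1,\dots,a^l\in\R^m$ have Gram matrix $\Sigma$, and let $\nu$ be the size of the union of their supports. We replace the $\nu$ relevant $\xi_i$ by Gaussian vectors, and bound the indicator of $\{|a^j\cdot\xi|\le1\text{ for all }j\}$ by $\exp\big(\frac{sn}2(l-\sum_j|a^j\cdot\xi|^2)\big)$, for $s>0$. This gives
\begin{align}\label{eq:chernoff}
\PP(a^j\cdot\xi\in B\text{ for all }j)\le(2\sqrt n)^\nu\Big(\frac{e^{sl}}{\det(I_l+s\Sigma)}\Big)^{n/2}.
\end{align}
Taking $l=s=1$ and $a^1=a/q$ yields \eqref{eq:relation}.

\medskip
i) If $|a|^2=5$, then \eqref{eq:relation} gives $n^{O(1)}(e/6)^{n/2}$. Otherwise $\mathcal A$ contains two distinct vectors of squared norm $3$. They are not opposite, as their entries sum to $1$, so their inner product is at most $2$ in absolute value. With $s=1/2$, the determinant in \eqref{eq:chernoff} is at least $\frac{25}4-1=\frac{21}4$. The claim follows from $\frac12\log\frac6e>\frac12\log\frac{21}{4e}>0.32$.

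\medskip
ii) Squared norms and inner products of short vectors take finitely many values. By Ramsey's theorem, there is an absolute $L$ such that any $L$ short vectors include $100$ with a common squared norm $\alpha\ge3$ and a common pairwise inner product $\beta\in\Z$. Their Gram matrix has the eigenvalue $\alpha-\beta\ge1$ with multiplicity $99$, and the eigenvalue $\alpha+99\beta$. The latter is nonnegative and $\alpha\le5$, so $\beta\ge0$.

Take $s=1/10$. The determinant in \eqref{eq:chernoff} is at least $1.3^{100}$ if $\beta=0$, and at least $11\cdot1.1^{99}$ if $\beta\ge1$. In both cases it exceeds $6e^{10}$, and $1/6<e/8$.

\medskip
iii) For $c\in\Z^{m+1}$, let $\nu(c)$ be the number of nonzero entries of $c$. For every integer $h\ge1$,
\begin{align*}
\sum_{|c|^2=h}(2\sqrt n)^{\nu(c)}&\le e^n\Big(1+2\sqrt n\sum_{j\in\Z\setminus\{0\}}e^{-nj^2/h}\Big)^{m+1}\\
&\le e^n\big(1+2\sqrt{\pi h}\big)^{m+1}\le(5e)^nh^{0.495n}.
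\end{align*}
By \eqref{eq:relation}, the relations of height $h$ contribute at most $(5e^{3/2}h^{-1/200})^n$. Let $h_0=100^{200}$. For $n\ge400$, the heights $h\ge h_0$ contribute at most
\[
0.23^n\sum_{h\ge h_0}(h_0/h)^2=O(0.23^n).
\]
There are only $n^{O(1)}$ relations of height less than $h_0$. Each long one contributes at most $2^{-n}$ if $q\ge2$. If $q=1$ its height is at least $8$, and it contributes at most $n^{O(1)}(e/8)^{n/2}$ by \eqref{eq:relation}. We conclude with $0.23<1/2<\sqrt{e/8}$. \qed

\subsection{Proof of Lemma \ref{lem:gradient}}\label{sec:proof_gradient}

Let $V=e^{u_0}=(4/3)^{n/2}$. As $g$ has compact support, $F$ is supported in a centered ball $B$ of volume $Ve^{o(n)}$, and $\|F\|_\infty\le V^{-1/2}e^{o(n)}$. Besides, $|P|\le1$, $P(\lambda,\pm\lambda)=1$, and $P(\cdot,\lambda')$ has mean zero on every centered sphere.

The pairs with $\lambda'=\pm\lambda$ contribute $2\sum_\lambda F(\lambda)^2$ to $\mathcal C$. By \eqref{eq:var}, this sum has mean $2\|F\|_2^2\to\|g\|_2^2/2$, and variance $O(\|F\|_\infty^2\|F\|_2^2)\to0$. The other proportional pairs contribute $O(2^{-n/2})$ in $L^1(\PP)$, as in the derivation of \eqref{eq:var}. It remains to prove that the sum $\mathcal C'$ over linearly independent pairs tends to $0$ in $L^2(\PP)$. We have
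\[
\mathcal C'^2=\sum F(\lambda_1)F(\lambda_2)F(\lambda_3)F(\lambda_4)P(\lambda_1,\lambda_2)P(\lambda_3,\lambda_4),
\]
where both $(\lambda_1,\lambda_2)$ and $(\lambda_3,\lambda_4)$ are linearly independent. Each term is at most $V^{-2}e^{o(n)}$ in absolute value. We split the sum according to the rank of the quadruple.

\medskip\noindent\textbf{Rank 4.} By \eqref{eq:siegel} the expectation is an integral over $(\R^n)^4$. It vanishes, because $F$ is radial and $P$ has spherical mean zero.

\medskip\noindent\textbf{Rank 3.} Up to sign, the quadruple satisfies exactly one equation $\sum_ic_i\lambda_i=0$ with $c\in\Z^4$ primitive. The constraint on the two pairs only excludes the vectors $c$ supported in $\{1,2\}$ or in $\{3,4\}$. For a given $c$, choose $l$ with $c_l\ne0$. By Lemma \ref{lem:mean} i), the expected contribution of $c$ is $|c_l|^{-n}$ times an integral over the three other vectors. By \eqref{eq:relation}, the corresponding sum of absolute values has expectation at most $Ve^{o(n)}(e/|c|^2)^{n/2}$, which is summable over $c$ for $n\ge5$.

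If $c_i=0$ for some $i$, then $\lambda_i$ is a free variable on which $\lambda_l$ does not depend, and integrating over its direction gives $0$. Otherwise $|c|^2\ge4$. Hence the total contribution is at most
\[
Ve^{o(n)}\sum_{c\in\Z^4,\ |c|^2\ge4}\Big(\frac e{|c|^2}\Big)^{n/2}\le e^{o(n)}\Big(\frac43\cdot\frac e4\Big)^{n/2},
\]
which tends to $0$ since $e<3$.

\medskip\noindent\textbf{Rank 2.} Each of $\lambda_3$ and $\lambda_4$ is obtained from $(\lambda_1,\lambda_2)$ through a unique relation, which we view as a vector of $\Z^3$. If both relations have height $2$, then $(\lambda_3,\lambda_4)$ is one of the eight signed permutations of $(\lambda_1,\lambda_2)$. These terms have expectation $8\|F\|_2^4\,\E P(\theta,\theta')^2$, where $\theta,\theta'$ are independent uniform directions, and this tends to $0$.

Otherwise the relation $c$ of larger height satisfies $|c|^2\ge3$, and there are at most $(3|c|)^3$ choices for the other one. By Lemma \ref{lem:mean} i) and \eqref{eq:relation}, the expected number of such quadruples in $B^4$ is at most
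\[
V^2e^{o(n)}\sum_{c\in\Z^3,\ |c|^2\ge3}|c|^3\Big(\frac e{|c|^2}\Big)^{n/2}\le V^2e^{o(n)}\Big(\frac e3\Big)^{n/2}.
\]
Their contribution is therefore at most $e^{o(n)}(e/3)^{n/2}$, which tends to $0$ as well. \qed

\end{document}
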